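\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,bm,enumitem}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\ALG}{ALG}
\DeclareMathOperator{\LP}{LP}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calT}{\mathcal{T}}
\setlist{topsep=3pt,itemsep=1pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Deterministic Truthful Combinatorial Auctions\\ with Subpolynomial Approximation Guarantees}
\author{Claude}
\date{Autonomous unpublished manuscript}

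\begin{document}
\maketitle

\begin{abstract}
We study deterministic truthful auctions of $m$ items to $n$ bidders with private subadditive valuations. With polynomial communication, the best known approximation guarantee is $O(\sqrt{m/\log m})$, even for submodular valuations. It is attained by a maximal-in-range (VCG-based) mechanism, and no such mechanism does better than $\Omega(\sqrt m/\log m)$~\cite{QW24}. We show that deterministic truthful mechanisms in general need not lose any polynomial factor:
\begin{itemize}
\item For every $\varepsilon>0$, there is a deterministic truthful $O_\varepsilon(m^\varepsilon\log^{15}n)$-approximation for subadditive valuations. Its communication is polynomial, with an exponent independent of $\varepsilon$.
\item In particular, for $n=\poly(m)$ there is a deterministic truthful $m^{o(1)}$-approximation with polynomial communication. A maximal-in-range mechanism needs $2^{m^{1-o(1)}}$ communication to match this guarantee, even for submodular valuations.
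\end{itemize}
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents
\newpage

\section{Introduction}

A combinatorial auction divides items $M\coloneqq[m]$ among bidders $N\coloneqq[n]$. Bidder $i$ privately knows a valuation $v_i:2^M\to\mathbb R_+$ and wants to maximize their value minus their payment. The seller wants disjoint bundles $A_1,\dots,A_n$ with large welfare $\sum_i v_i(A_i)$. We consider \emph{subadditive} valuations, those with $v_i(S\cup S')\le v_i(S)+v_i(S')$. They include all submodular and XOS valuations.

One would like an auction that is truthful, deterministic, and communication-efficient. Any two of these requirements are compatible with good welfare. The VCG mechanism is optimal but uses exponential communication. Without incentives, polynomial communication gives a $2$-approximation~\cite{Feige09}. With randomization, there is a universally truthful $O((\log\log m)^3)$-approximation~\cite{AKS21}.

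Under all three requirements, the guarantee has barely moved since the $O(\sqrt m)$-approximation of Dobzinski, Nisan and Schapira from 2005~\cite{DNS10}. Qiu and Weinberg~\cite{QW24} improved it to $O(\sqrt{m/\log m})$, which remains the state of the art (see~\cite{Qiu26,RS26}).

\subsection{Beyond Maximal-in-Range Mechanisms}

Both of these deterministic mechanisms are \emph{maximal-in-range} (MIR): they maximize welfare exactly over a fixed collection of allocations and charge VCG payments. That approach has reached its limit.

\begin{theorem}[\cite{QW24}]\label{thm:QW}
Let $k=\Omega(\log m)$ and $n=\Omega(\sqrt{m/k})$. An MIR mechanism for submodular valuations that uses $2^k$ communication has approximation ratio $\Omega(\sqrt{m/(k\log(m/k))})$.
\end{theorem}

Qiu and Weinberg record the conjecture that MIR mechanisms are optimal among deterministic truthful mechanisms, and they single out the power of general deterministic mechanisms as the main open problem. Our result refutes the conjecture for submodular, XOS, and subadditive valuations. It also rules out every lower bound of the form $m^{\Omega(1)}$ for these classes with polynomially many bidders. Below, $b$ is the number of bits in a value.

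\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ such that, for every $\varepsilon>0$ and $n\ge2$, some deterministic truthful mechanism for subadditive valuations is $O_\varepsilon(m^\varepsilon\log^{15}n)$-approximate and uses $O_\varepsilon((mnb)^{C_0})$ bits of communication. The mechanism is individually rational and its payments are nonnegative.
\end{theorem}

Letting $\varepsilon$ tend to $0$ slowly with $m$, and comparing with Theorem~\ref{thm:QW}, gives the following.

\begin{corollary}\label{cor:main}
If $\log n=m^{o(1)}$, there is a deterministic truthful $m^{o(1)}$-approximation for subadditive valuations with $\poly(m,n,b)$ communication. In contrast, an $m^{o(1)}$-approximate MIR mechanism for $n=m$ submodular bidders uses $2^{m^{1-o(1)}}$ communication.
\end{corollary}

Table~\ref{table} compares the bounds. Truthfulness has the same meaning here as in~\cite{QW24}: following the protocol is an ex-post Nash equilibrium. The result concerns communication only, and the constants hidden by $O_\varepsilon$ are very large.

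\begin{table}[ht]
\centering\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|c}
Deterministic truthful mechanisms & Subadditive/XOS/Submodular\\\hline
Best previous mechanism & $O(\sqrt{m/\log m})$ \cite{QW24}\\
Lower bound for MIR mechanisms & $\Omega(\sqrt m/\log m)$ \cite{QW24}\\
Lower bound with value queries only & $m^{1/2-o(1)}$ \cite{DV16}\\
\textbf{This paper} & $\bm{m^{o(1)}}$ (Cor.~\ref{cor:main})
\end{tabular}
\caption{Approximation ratios with polynomially many bidders and polynomial communication.}\label{table}
\end{table}

\subsection{Technical Highlights}

\textbf{Technical Background: Randomized Mechanisms.}
Randomized mechanisms such as~\cite{DNS06,Dobzinski07} use their coins for two purposes. One is to pick a posted price, using information from bidders who are then discarded. The other is to choose between a posted-price market, which is good when welfare is spread out, and a sale to one bidder, which is good when that bidder dominates. A deterministic mechanism must make both choices from the bids. Near the boundary between two choices, every bidder that matters may be able to change the outcome.

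\medskip
\textbf{Technical Highlight: Several Markets at Once.}
We run a constant number of posted-price markets, called \emph{stalls}, on disjoint intervals of bidders. A stall has a \emph{label}, which includes a price and a partition of the items into valuable intervals. A bidder may buy from a stall only if they cannot change its label. Two hat-guessing arguments show that, when all bidders are small, some valuable stall admits every bidder in its interval. Concurrent stalls divide the items by a rule that looks at two labels at a time, so no buyer can influence which items their stall sells.

\medskip
\textbf{Technical Highlight: Large Bidders.}
A constant number of the largest bidders, the \emph{leaders}, are ignored when labels are computed. Selling to them raises two problems.

First, a leader may be barely above the threshold for being a leader. Any bundle we want them to buy must be one they can afford at that threshold, and it must leave enough for the stalls. We give each bidder a fixed, random-like \emph{personal partition} of the items, and we order bidders by the value of their best part. Every leader can then afford a part. Only a constant number of personal partitions can damage a given stall, so some leader's partition is harmless.

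Second, a leader could pretend to be small, so they must keep any stall offer they would have had. They may then decline a valuable bundle in favor of a cheap one, after everybody else has made room for them. We arrange that at most one leader has such an offer. If that leader declines, another leader buys instead. This is where subadditivity is most important. Either the replacement has a valuable alternative that avoids the contested items, or their value is so concentrated that their effect on the first leader's decision is known in advance.

\subsection{Related Work}

The closest works are~\cite{DNS10,QW24}, discussed above. Earlier lower bounds for MIR mechanisms appear in~\cite{DN11,DSS15}. For unrestricted deterministic truthful mechanisms, constant-factor separations from algorithms are known~\cite{AKSW20,RTWZ24}, building on~\cite{Dobzinski16}. Polynomial lower bounds hold when only value queries are allowed~\cite{DV16}. They also hold when following the protocol must be a dominant strategy~\cite{DRV22,Qiu26}; for XOS valuations (over a wider range of values than ours), Qiu~\cite{Qiu26} proves a bound of $\Omega((m/k)^{1/5})$ with $2^k$ communication. For randomized mechanisms and XOS valuations, Rubinstein and Singla~\cite{RS26} recently obtained an $O(\log\log m)$-approximation.

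Several of our tools are borrowed. Rounding with a shift, so that no bidder affects the result, is the consensus estimate of Goldberg and Hartline~\cite{GH03}. Aggarwal et al.~\cite{AFGHIS11} used hat guessing to derandomize digital-goods auctions, and Lemma~\ref{lem:pair} is in the style of hat strategies on complete bipartite graphs~\cite{BHKL08,ABST20}. Lemmas~\ref{lem:posted} and~\ref{lem:price} are versions of standard posted-price arguments~\cite{DNS06,Dobzinski07}. Lemma~\ref{lem:district} uses the rounding method of Beck and Fiala~\cite{BF81}, and is similar in spirit to the labelings of~\cite{MV15}.

\section{Preliminaries and Notation}

\subsection{Formal Statement of the Model}

Valuations are monotone and subadditive, satisfy $v_i(\emptyset)=0$, and take integer values below $2^b$. Write $V_i\coloneqq v_i(M)$. Bidders are ordered from left to right by number, and ``first'' and ``earlier'' refer to this order. A bidder's \emph{best} set in a collection is the most valuable one, with ties broken by a fixed order.

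We specify an outcome rule under which each bidder receives a utility-maximizing entry of a menu determined by the other bidders. We then compute that outcome in the blackboard model. As usual, a bidder may only send messages that, together with their earlier ones, are consistent with some valuation. A deviation is then equivalent to a misreport, so following the protocol is an ex-post Nash equilibrium.

A \emph{fractional allocation} assigns weights $x_{i,S}\ge0$ so that each bidder has total weight at most $1$ and each item $a$ has \emph{load} $\sum_{i}\sum_{S\ni a}x_{i,S}\le1$. Let $\LP(I)$ be the maximum of $\sum x_{i,S}v_i(S)$ over fractional allocations to the bidders $I$. This function is monotone and subadditive in $I$, with $\LP(\{i\})=V_i$ and $\OPT\le\LP(N)$.

\subsection{Parameters}

\begin{proposition}[\cite{Erdos63}]\label{prop:tournament}
For every $k$ there is a finite tournament in which, for every set of at most $k$ vertices, some vertex beats all of them.
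\end{proposition}

Fix an integer $t\ge1$. Let $\Delta\ge1$ be the absolute constant of Lemma~\ref{lem:neighbors}; it depends on none of the parameters below. Put
\[
D\coloneqq2^{\Delta+2},\quad Q\coloneqq8\Delta^2,\quad H\coloneqq8D^2t,\quad L\coloneqq D^2H^D,\quad z\coloneqq8DQ^\Delta L(\Delta+1)+2 .
\]
Fix a tournament on $[T]$ given by Proposition~\ref{prop:tournament} for $k=3z$, and put
\begin{gather*}
K\coloneqq20+240zT,\qquad r_\iota\coloneqq8zQ^\Delta(2+2^{\Delta+z})(4\Delta^2Q^\Delta)^\iota\quad(0\le\iota\le K),\\
E\coloneqq(3t+1)(1+2^tr_K+4^tr_KL),\qquad \ell_1\coloneqq E^2+1,\qquad \ell_2\coloneqq2^{\ell_1}.
\end{gather*}
All of these depend only on $t$. By adding worthless items and zero bidders, assume that $m=B^t$ for an integer $B\ge2$, and that $n>z+1$ is a power of two. This changes $m$ and $n$ by factors depending only on $t$. Finally, let
\[
\lambda\coloneqq\lceil\log_2(4mn)\rceil,\qquad \Gamma\coloneqq(K+10)B\lambda,\qquad \theta_s\coloneqq\Gamma^s\ \ (s\in\mathbb Z),\qquad \eta\coloneqq\frac1{C_t\Gamma^6},
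\]
where $C_t$ is a sufficiently large integer depending only on $t$.

\subsection{Personal Partitions, Leaders, and Views}

\begin{lemma}\label{lem:partitions}
There are partitions $\Pi_1,\dots,\Pi_n$ of $M$, each into $B$ possibly empty \emph{parts}, such that any $t$ of the $nB$ parts have fewer than $3t\lambda$ items in common.
\end{lemma}
\begin{proof}
In each partition, place each item in an independent uniform part. Let $k=3t\lambda$. Parts of the same partition are disjoint. Any $t$ parts of different partitions share $k$ items with probability at most $\binom mk m^{-k}\le2^{1-k}$. There are at most $(nB)^t\le2^{t\lambda}$ choices of parts, so a union bound finishes the proof.
\end{proof}

Bidder $i$ \emph{owns} the parts of $\Pi_i$. Their \emph{score} is $\max_{P\in\Pi_i}v_i(P)$, which lies in $[V_i/B,V_i]$. Ties in score are broken by bidder number. The $z$ highest-scoring bidders are the \emph{leaders} $Z$. The next bidder is $u$, their score is $\rho$, and $Z^+\coloneqq Z\cup\{u\}$. Let $v^A$ be the profile $v$ with the valuations of $A$ replaced by zero, and let $W$ be the value of $\LP(N)$ in $v^Z$. Note that $W\ge\rho$.

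For a bidder $j$, let $Y_j$ be the $z$ highest-scoring bidders other than $j$. The \emph{view} of $j$ is the profile $v^{Y_j\cup\{j\}}$. Both are determined by $v_{-j}$. If $j\notin Z$ then $Y_j=Z$. If $j\in Z^+$ then $Y_j=Z^+\setminus\{j\}$, and the view is $v^{Z^+}$.

\section{Labels That No Buyer Can Change}\label{sec:labels}

Fix a set $I$ of bidders, a number $\theta>0$, and an integer $2\le r\le r_K$. Call $I$ \emph{rich} if $\LP(I)\ge\theta$ and $V_i\le\eta\theta$ for all $i\in I$. Put
\[
\varphi\coloneqq\frac{\theta}{16tB\lambda},\qquad\psi\coloneqq\frac{\varphi}{2r}.
\]

\subsection{Posted Prices}

A set $S$ is \emph{$p$-supported} for $i$ if $p|S|\le\eta\theta$ and $v_i(S')\ge p|S'|$ for all $S'\subseteq S$. Let $\Phi_p(X)$ be the maximum of $\sum x_{i,S}\,p|S|$ over fractional allocations to $I$ of $p$-supported subsets of $X$.

Subsets of $p$-supported sets are $p$-supported. Hence $\Phi_p$ is monotone and subadditive, and deleting items from a solution costs $p$ times their total load. Deleting one item, or setting one valuation to zero, lowers $\Phi_p$ by at most $\eta\theta$.

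\begin{lemma}\label{lem:posted}
If the bidders of $I$ in turn buy a utility-maximizing set of remaining items of $X$ at price $p/2$ per item, the welfare is at least $\Phi_p(X)/2$.
\end{lemma}
\begin{proof}
Let $x$ attain $\Phi_p(X)$ and let $X'$ be the set of sold items. Bidder $i$ could have bought $S\setminus X'$ for any $S\subseteq X$, so their utility is at least $\sum_Sx_{i,S}\frac p2|S\setminus X'|$. The utilities therefore sum to at least $\frac12\Phi_p(X)-\frac p2|X'|$, and the revenue is $\frac p2|X'|$.
\end{proof}

\begin{lemma}\label{lem:price}
If $I$ is rich, then $\Phi_p(M)\ge2\varphi$ for some $p\in\{\theta B^{-k}:0\le k\le3t\}$.
\end{lemma}
\begin{proof}
Let $h_m=\sum_{k\le m}1/k\le\min\{\lambda,m^2/2\}$. Given $i$ and a nonempty $S$, put $S_0=S$. While $S_k\ne\emptyset$, choose a nonempty $R_k\subseteq S_k$ minimizing $p_k=v_i(R_k)/|R_k|$, and let $S_{k+1}=S_k\setminus R_k$. Then $S_k$ is $p_k$-supported, and
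\[
v_i(S)\le\sum_kp_k|R_k|=\sum_kp_k|S_k|\cdot\frac{|R_k|}{|S_k|}\le h_m\max_kp_k|S_k| .
\]
In an optimal solution for $\LP(I)$, replace each $S$ by the maximizing $S_k$, valued at $p_k|S_k|$. The total is at least $\theta/h_m$. Sets with $p_k<\theta/m^3$ contribute at most $\theta/m^2\le\theta/(2h_m)$. Round every other $p_k$ down to one of the $3t+1$ listed prices. Some price receives at least $\theta/(2h_mB(3t+1))\ge2\varphi$.
\end{proof}

\subsection{Computing a Label}

\begin{definition}[Label]\label{def:label}
The \emph{run} on $I$ with \emph{shift} $\xi\in[0,1)$ has three steps.
\begin{enumerate}
\item Let $p$ be the largest price in Lemma~\ref{lem:price} with $\Phi_p(M)/\varphi-1-\xi\ge0$. If there is none, the run fails.
\item For each $h\in[r-1]$, let $g_h(x)$ be $4(h+\frac18-r\Phi_p([x])/\varphi)$, clipped to $[0,1]$. Start from the pair $(0,m)$ and repeat the following $t$ times. Divide the current pair evenly by points $x_0<\dots<x_B$, and replace it with $(x_k,x_{k+1})$, where
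\[
k=\Big\lfloor\xi+\sum_{i=1}^{B-1}g_h(x_i)\Big\rfloor .
\]
Call the final pair $(c_h-1,c_h)$. Cutting $M$ after items $c_1,\dots,c_{r-1}$ gives $r$ intervals, the \emph{zones}.
\item For each zone $J$ and each family $\calT$ of at most $D$ parts, let
\[
\Psi(\calT)\coloneqq\min\Big\{\psi,\ \Phi_p\big(J\setminus\textstyle\bigcup\calT\big)\Big\},\qquad
f(\calT)\coloneqq\min_{P\in\calT}\Psi(\calT\setminus\{P\})-\Psi(\calT)\quad(\calT\ne\emptyset).
\]
If $4Df(\calT)/\psi-1-\xi\ge0$, declare the owners of all parts in $\calT$ \emph{harmful} for $J$.
\end{enumerate}
The \emph{label} consists of the price, the zones, and the harmful bidders of each zone.
\end{definition}

Call $\calT$ \emph{critical} for $J$ if $f(\calT)\ge\psi/(8D)$.

\begin{lemma}\label{lem:label}
If the run does not fail, then $0<c_1<\dots<c_{r-1}<m$, and every zone $J$ satisfies:
\begin{enumerate}[label=(\alph*)]
\item $\Phi_p(J\setminus\bigcup\calT)\ge\psi/2$ for every family $\calT$ of at most $D$ parts whose owners are not harmful for $J$;
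\item at most $L$ families are critical for $J$, and at most $L$ bidders are harmful for $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $g_h$ is nonincreasing, with $g_h(0)=1$ and $g_h(m)=0$. In Step~2, $k$ is at least the number of $i\in[B-1]$ with $g_h(x_i)=1$, and at most the number with $g_h(x_i)>0$. So $g_h$ stays positive at the left end of the pair and below $1$ at the right end. Therefore
\[
(h-\tfrac18)\varphi/r<\Phi_p([c_h])<(h+\tfrac18)\varphi/r+\eta\theta .
\]
Since $\eta\theta\le\varphi/(4r)$, the cuts increase, and subadditivity gives $\Phi_p(J)\ge\psi$ for every zone. In (a), every nonempty subfamily of $\calT$ has $f<\psi/(2D)$. Induction gives $\Psi(\calT)\ge\psi-|\calT|\psi/(2D)\ge\psi/2$.

For (b), fix for each family $\calT'$ a solution on $J\setminus\bigcup\calT'$ of value exactly $\Psi(\calT')$. Its loads $y_a\le1$ sum to at most $\psi/p$. Call a part \emph{heavy} for $\calT'$ if its total load is at least $\psi/(8D^2p)$.

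Suppose that $H$ parts are heavy, and let $d_a$ be the number of them containing item $a$. Then $\sum_ay_ad_a\ge t\psi/p$. Items with $d_a<t$ contribute at most $(t-1)\psi/p$. By Lemma~\ref{lem:partitions} there are at most $3t\lambda2^H$ other items, so $\psi/p\le3t\lambda H2^H$. But $p\le\eta\theta$ because $\Phi_p(M)>0$, so $\psi/p\ge1/(32tB\lambda r\eta)$. This is a contradiction for large $C_t$.

If $\calT$ is critical and $\calT'\subsetneq\calT$, then $\Psi(\calT')-\Psi(\calT)\ge f(\calT)$, so some part in $\calT\setminus\calT'$ is heavy for $\calT'$. Every critical family can thus be built from $\emptyset$ by adding one heavy part at a time. There are at most $DH^D$ such families, and their parts have at most $L$ owners.
\end{proof}

\subsection{Choosing the Shift}

Each test in a run compares a quantity with $0$ (Steps~1 and~3) or with the integers (Step~2). The \emph{margin} of the run is the least distance in any of these comparisons. Changing one valuation to or from zero moves each tested quantity by at most
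\[
\delta\coloneqq16BDr_K\,\eta\theta/\varphi ,
\]
and $4\delta\ell_2<1$ for large $C_t$. A run that does not fail is \emph{firm} if its margin exceeds $\delta$, and \emph{safe} if its margin exceeds $2\delta$. One such change leaves the label of a firm run unchanged, and it leaves a safe run firm.

\begin{lemma}\label{lem:shifts}
If $I$ is rich and $\ell\le\ell_2$, at most $E$ of the shifts $0,1/\ell,\dots,(\ell-1)/\ell$ give a run that is not safe.
\end{lemma}
\begin{proof}
No run fails, by Lemma~\ref{lem:price}. Consider all shifts together. Each floor in Step~2 has at most two outcomes. So for each of the $3t+1$ prices, at most $r2^t$ different sums are tested, and at most $r4^t$ different zones occur. In Step~3, a family that is not critical is at distance more than $1/2$ from its threshold. This leaves at most $E$ tests, and each is within $2\delta$ of a threshold for at most one of the shifts.
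\end{proof}

\begin{lemma}\label{lem:pair}
For disjoint bidder sets $I_1,I_2$, there is a rule that chooses the shift of each set from the valuations of the other, such that at least one of the two runs is safe whenever both sets are rich.
\end{lemma}
\begin{proof}
Give $I_1$ the $\ell_1$ shifts of Lemma~\ref{lem:shifts}, named by the elements of $[\ell_1]$. Give $I_2$ the $\ell_2$ shifts, named by the subsets of $[\ell_1]$. Let $U_1$ and $U_2$ be the sets of names of their unsafe shifts. Assign to $I_2$ the shift named $U_1$. Assign to $I_1$ the least element of $[\ell_1]$ outside $\bigcup\{U\in U_2:|U|\le E\}$, or $1$ if there is none.

If both sets are rich, this union has at most $E^2<\ell_1$ elements. If the shift of $I_2$ is unsafe, then $U_1\in U_2$, so the shift of $I_1$ lies outside $U_1$.
\end{proof}

The \emph{color} of the pair $(I_1,I_2)$ is \emph{right} if the run on $I_2$ is safe, and \emph{left} otherwise.

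\section{Markets for Small Bidders}\label{sec:stalls}

This section has three parts. We first decide which intervals of bidders get a stall. We then show that a stall can list all of its possible competitors without looking at its own bidders. Finally we divide the items.

\subsection{Part 1: Selecting the Stalls}

An \emph{$s$-group} is a minimal dyadic interval $G$ of bidders with $\LP(G)\ge\theta_s$. The $s$-groups are disjoint, and we list them from left to right. The \emph{rank} of a bidder in a list of disjoint intervals is the number of entries that start at or before that bidder. Whether $G$ is a group depends only on the valuations in $G$. So changing one valuation removes at most one $s$-group, adds at most one, and changes each rank by at most $1$.

\begin{lemma}\label{lem:groups}
If all $V_i<\theta_s$, every dyadic interval $U$ with $\LP(U)\ge\theta_{s+1}$ contains more than $K+10$ $s$-groups.
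\end{lemma}
\begin{proof}
Suppose $U$ contains $k\ge1$ groups. Each has value below $2\theta_s$, since its two halves have value below $\theta_s$. The rest of $U$ splits into at most $k\log_2n$ dyadic intervals that contain no group, each of value below $\theta_s$. Hence $\Gamma\theta_s\le\LP(U)<k\lambda\theta_s$.
\end{proof}

Call the numbers $21,\dots,K$ \emph{slots}, and divide them into consecutive ranges as follows.
\begin{itemize}
\item There are $2z$ \emph{districts}. The choice of district keeps a stall away from the other leaders.
\item A district has $T$ \emph{segments}, numbered by $[T]$. The choice of segment ensures that at most one leader has a stall.
\item A segment has three \emph{blocks}, numbered $0,1,2$. The choice of block handles bidders who create or destroy a group.
\item A block has two \emph{sites} of $20$ slots each. The two sites guess each other's color.
\end{itemize}

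Let $x$ be a multiset of $z$ numbers from $\{20,\dots,K+1\}$. A district $d$ is \emph{free} for $x$ if it contains no element of $x$. For such $d$ and $c\in\{0,1,2\}$, let $x^{d,c}$ be obtained by adding $c-1$ to every element of $x$ beyond $d$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:district}
One can choose a free district $\dist(x)$ for every $x$ so that, for each $c\in\{0,1,2\}$ and each multiset $y$, at most six multisets $x$ satisfy $x^{\dist(x),c}=y$.
\end{lemma}

\begin{definition}[Gap]
Fix a profile with $s$-groups $G_1,G_2,\dots$. Let $k$ be the 9th or 11th slot of a site and let $c\in\{0,1,2\}$. The \emph{gap} with scale $s$, slot $k$ and \emph{count} $c$ is the set $I$ of bidders strictly between $G_{k-1}$ and $G_{k+c}$. Its \emph{adjusted list} is the list of $s$-groups with the $c$ groups inside $I$ replaced by the single entry $I$. We require that $I$ be nonempty and that this list have length at least $K$. Ranks in it are \emph{adjusted ranks}.

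In the adjusted list, each site has a \emph{left side}, the bidders strictly between its 8th and 10th entries, and a \emph{right side}, those strictly between its 10th and 12th entries. Thus $I$ is one side of its own site. The \emph{footprint} of $I$ is the interval from the 8th through the 12th entry of that site.

The \emph{index} of the $a$-th site at scale $s$ is $\iota=2a+(s\bmod2)$. Labels and the color of a site are computed on its two sides with $\theta=\theta_s$, $r=r_\iota$, and the shifts of Lemma~\ref{lem:pair}.
\end{definition}

\begin{definition}[Selected]\label{def:selected}
A gap $I$ with scale $s$ and slot $k$ is \emph{selected} for a set $Y$ of $z$ bidders if the following hold.
\begin{enumerate}[label=(S\arabic*)]
\item Slot $k$ lies in $\dist(x)$, where $x$ is the multiset of adjusted ranks of $Y$, clipped to $[20,K+1]$. In particular $Y\cap I=\emptyset$.
\item For some $o\in\{0,1\}$, the segment number of $k$ is the least vertex of the tournament that beats all \emph{marked} vertices, defined as follows. Each bidder of $Y$ gives three numbers: their adjusted rank, their rank among the $(s-1)$-groups disjoint from $I$, and $o$ plus their rank among the $(s+1)$-groups disjoint from $I$. Each of these numbers that is a slot marks its segment number.
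\item The block number of $k$ equals the length of the adjusted list modulo $3$.
\item If $k$ lies in the first site of its block, $I$ is the side named by the color of the second site. If $k$ lies in the second site, $I$ is the side opposite to the color of the first site.
\end{enumerate}
\end{definition}

Changing valuations inside $I$ may change the count. It changes neither the adjusted list nor any of (S1)--(S4).

\begin{definition}[Stall]
Bidder $j$ \emph{holds} the \emph{stall} $e=(s,k,I,Y_j)$ if $j\in I$ and, in the view of $j$:
\begin{itemize}
\item $I$ is a gap with scale $s$, slot $k$ and count at most $1$, and it is selected for $Y_j$;
\item $\theta_{s+2}\le\LP(N)\le4\theta_{s+3}$, and all $V_i\le\eta\theta_s$;
\item the run on $I$ is firm.
\end{itemize}
The label of that run is the \emph{label of $e$}.
\end{definition}

If $j\notin Z$, restoring $v_j$ turns the view into $v^Z$. So in $v^Z$ the gap is selected for $Z$, has count at most $2$, and has the same label. A stall held by a leader has no other holder, because the sets $Y_j$ differ. Hence all holders of a stall agree on its label.

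\begin{lemma}\label{lem:scales}
Let $F$ be the footprint of a gap of scale $s$ in some profile. Consider any profile that differs from it in at most two bidders and has all $V_i<\theta_{s-2}$. In that profile:
\begin{enumerate}[label=(\alph*)]
\item for $s'\in\{s-2,s-1\}$, more than $K+10$ $s'$-groups lie before $F$;
\item for $s'\in\{s+1,s+2\}$, at most one $s'$-group starts at or before the end of $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
At least $25$ $s$-groups lie before $F$, and at most $K$ start at or before its end. For (a), apply Lemma~\ref{lem:groups} to the first $s$-group. If (b) failed, a whole $s'$-group would lie before the end of $F$, and it would contain more than $K+10$ $s$-groups.
\end{proof}

\begin{lemma}\label{lem:structure}
In every profile:
\begin{enumerate}[label=(\alph*)]
\item the scales of any two held stalls differ by at most $1$;
\item distinct held stalls have disjoint footprints and different indices;
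\item at most one bidder of $Z^+$ holds a stall.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose a bidder outside $Z^+$ holds a stall of scale $s$. Their view includes $u$, so every non-leader has $V_i\le B\rho\le B\eta\theta_s\le W/2$. Every view is $v^Z$ with one non-leader set to zero, so it has $\LP(N)\in[W/2,W]$. If no such bidder exists, all holders have the same view. In both cases, held scales $s_1,s_2$ satisfy $\theta_{s_2+2}\le8\theta_{s_1+3}$, which gives (a).

Consider the views of all holders, together with $v^Z$ if some holder is outside $Z^+$. Any two of these profiles differ in at most two bidders. For every held scale $s$, their values are at most $B\eta\theta_{s+1}<\theta_{s-2}$. So Lemma~\ref{lem:scales} applies to every held stall in each of them.

(b) Stalls of scales $s$ and $s+1$ have indices of different parity. In the view of the holder of the first, more than $K+10$ $s$-groups precede the footprint of the second. So the footprints are disjoint.

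Now let $j$ and $j'$ hold stalls of the same scale. The two adjusted ranks of any bidder differ by at most $4$. So if the footprints meet, the stalls have the same site. It remains to show that stalls with the same site are equal.

If $j\ne j'$ and $j$ is a leader, then $j\in Y_{j'}$ has an adjusted rank in this site, which violates (S1) for $j'$. The same holds with the roles exchanged. So either $j=j'$ or both are non-leaders. In both cases the two gaps are selected for the same set in a common profile, with counts in $\{0,1,2\}$. By (S3) the counts are equal. The adjusted lists then agree on the other site of the block, so (S4) gives the same slot and hence the same stall.

(c) Suppose distinct $j,j'\in Z^+$ hold stalls. They have the same view, and $j\in Y_{j'}$. If the stall of $j$ has scale $s$ and slot $k$, the rank of $j$ among the $s$-groups is $k-1$ or $k$. By (a) and Lemma~\ref{lem:scales}, one of the three numbers that $j$ gives in (S2) for $j'$ is within $1$ of this rank. So the segment number of the stall of $j'$ beats that of $j$. The reverse holds by symmetry, which is impossible in a tournament.
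\end{proof}

By (b), each bidder holds at most one stall. We next show that one stall admits all of its bidders when the non-leaders are small.

\begin{lemma}\label{lem:good}
Suppose $2\theta_{s+2}\le W<2\theta_{s+3}$ and every non-leader has $V_i\le\eta\theta_s$. Then some stall $(s,k,I,Z)$ is held by every bidder of $I$.
\end{lemma}
\begin{proof}
Work in $v^Z$, which has more than $K+10$ $s$-groups. Apply the rules in (S1)--(S3) to the actual ranks of $Z$ at scales $s-1,s,s+1$ and to the actual number of $s$-groups. This picks a block.

Each of the four gaps $I$ of count $1$ in that block satisfies (S1)--(S3). Indeed, the district is free, so $I$ contains no leader and the adjusted ranks of $Z$ are the actual ones. By Lemma~\ref{lem:scales}, the marks are also the actual ones if we take $o=1$ exactly when an $(s+1)$-group meets $I$.

If the two sites have the same color, (S4) selects in the first site the side named by its own color. If not, it does so in the second site. Both sides of that site contain a group, so they are rich. By Lemma~\ref{lem:pair}, the run on the selected side $I$ is safe.

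Now set any $j\in I$ to zero. This cannot increase the number of groups in $I$, since every new group contains an old one. The gap stays selected, its shift is unchanged, and its run is firm. Also $\LP(N)$ stays in $[\theta_{s+2},4\theta_{s+3}]$. So $j$ holds the stall.
\end{proof}

\subsection{Part 2: Few Possible Competitors}

The next lemma fixes $\Delta$. It is essential that its bound does not grow with $z$ or $K$.

\begin{lemma}\label{lem:neighbors}
There is an absolute constant $\Delta$ and a rule that gives each held stall $e=(s,k,I,Y)$ a list $\calN(e)$ of at most $\Delta$ labels with their indices, such that:
\begin{enumerate}[label=(\alph*)]
\item $\calN(e)$ includes the label and index of every other held stall;
\item $\calN(e)$ is determined by $e$, the identity and valuation of the lowest-scoring bidder $y$ of $Y$, and the valuations outside $I\cup Y$.
\end{enumerate}
\end{lemma}
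\begin{proof}
Let $j'$ hold another stall $e'$. Put $A=Z^+$ if $j'\in Z^+$, and $A=Z$ otherwise. In $v^A$, the gap of $e'$ is selected for $A\setminus\{j'\}$ and has the label of $e'$. We show that the data in (b), together with an absolute constant number of guessed bits, determine this label and its index. The list collects the results of all guesses, omitting those that give no label or give the index of $e$.

\smallskip
\textbf{Step I: The profile outside $I$.}
Let $y'$ be the highest-scoring bidder outside $I\cup Y$. If the holder of $e$ is a non-leader, then $Z=Y$. Otherwise $Z^+$ is $Y$ together with that holder, and $u=y$. So $|A\setminus Y|\le1$, and $A\setminus I$ is one of $Y\setminus\{y\}$, $Y$, and $Y\cup\{y'\}$. Guess which. This determines $v^A$ outside $I$, and hence all of its groups that are disjoint from $I$.

\smallskip
\textbf{Step II: Ranks.}
For each $s'\in[s-2,s+2]$, guess the number of $s'$-groups of $v^A$ that meet $I$. For $s'<s$ guess it only modulo $3$; for $s'\ge s$ it is at most $3$. This gives the length of each list modulo $3$. It also gives the position of each group disjoint from $I$, whenever that position is at most $K+2$, and the ranks of $A$ clipped to $[2,K+2]$:
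\begin{itemize}
\item For $s'<s$, the first $K+10$ groups precede $I$, by Lemma~\ref{lem:scales}.
\item For $s'>s$, all bidders up to the end of $I$ have rank at most $1$. Later ranks follow from the guess.
\item For $s'=s$, the guess determines the rank of every bidder who is neither in $I$ nor in a group meeting $I$. The remaining bidders have rank, and adjusted rank for $e$, within $6$ of $k$. By (S1) none of them is in $Y$. So at most one is in $A$, and we guess that bidder's rank.
\end{itemize}

\smallskip
\textbf{Step III: The slot of $e'$.}
Guess the scale $s'\in\{s-1,s,s+1\}$ of $e'$ and its count $c$ in $v^A$.

Suppose $A=Z$, and let $x$ be the multiset in (S1) for $e'$. Then $x^{\dist(x),c}$ is the multiset of actual ranks of $Z$, clipped to $[20,K+c]$, which is known. Lemma~\ref{lem:district} leaves six choices for $x$, and each fixes the district and the marks at scale $s'$. By Lemma~\ref{lem:scales}, the marks at scale $s'-1$ come from the actual ranks. Those at scale $s'+1$ come from the actual ranks plus a common offset in $\{-1,0,1\}$. Guessing the offset fixes the segment, and (S3) fixes the block. Four slots remain.

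Suppose $A=Z^+$. Consider the bidders of $A$ whose rank at scale $s'$ lies in the 8th through 11th slot of some site. Bidder $j'$ is one of them, and their rank lies in the site of $e'$. By (S2), their segment number beats that of each of the others. At most one bidder has this property, so the site is determined. Two slots remain.

Finally, the footprint of $e'$ avoids $I$ by Lemma~\ref{lem:structure}. Its scale, slot and count therefore determine both sides of its site and their valuations. These determine its shift and its label.
\end{proof}

In particular, at most $\Delta+1$ stalls are held.

\subsection{Part 3: Dividing the Items}

Let $\calJ$ and $\calJ'$ be the zone partitions of two labels, with $r<r'$ zones. Number the zones of $\calJ$ from left to right by $0,\dots,r-1$, written in base $Q$. At most $2r'$ pairs in $\calJ\times\calJ'$ intersect. For $d\in[\Delta]$, take the least digit such that the zones with this $d$-th lowest digit occur in at most $2r'/Q$ intersecting pairs. Let $R_d(\calJ,\calJ')$ be the union of those zones.

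\begin{definition}[Clear]
Let $e$ have zone partition $\calJ$. A zone $J\in\calJ$ is \emph{clear} if:
\begin{itemize}
\item $J\subseteq R_d(\calJ,\calJ')$ whenever the $d$-th entry of $\calN(e)$ has a higher index than $e$ and has zones $\calJ'$;
\item $J\cap R_d(\calJ'',\calJ)=\emptyset$ for every $d\in[\Delta]$ and every entry of lower index, with zones $\calJ''$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:clear}
Clear zones of distinct held stalls are disjoint. A held stall with $r$ zones has at least $r/(2Q^\Delta)$ clear zones.
\end{lemma}
\begin{proof}
Two held stalls have different indices and list each other. For some $d$, the clear zones of the lower one lie in the set $R_d$ of the pair, and those of the higher one avoid it.

For the count, the first condition holds on a whole residue class of zones modulo $Q^\Delta$. Let $\calJ''$ have $r''\le r/(4\Delta^2Q^\Delta)$ zones. The zones meeting $R_d(\calJ'',\calJ)$ are covered by at most $r''$ stretches of consecutive zones, of total length at most $2r/Q$. At most $2r/Q^{\Delta+1}+r''\le r/(2\Delta^2Q^\Delta)$ of them lie in the class. There are at most $\Delta^2$ such sets, so half of the class remains.
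\end{proof}

A bidder is \emph{fit} for a label with $r$ zones if they are harmful for at most $r/(8DQ^\Delta)$ of its zones. By Lemma~\ref{lem:label}, at most $8DQ^\Delta L$ bidders are unfit for a given label. For a stall $e=(s,k,I,Y)$ and each sublist of $\calN(e)$, take the first two bidders of $Y$ who are fit for the label of $e$ and for all labels in the sublist. They exist by the choice of $z$. Let $\calD(e)$ be the set of all bidders obtained this way, so $|\calD(e)|\le D/2$.

A \emph{test partition} of $e$ is the common refinement of the zones of $e$, the zones of any sublist of $\calN(e)$, and the personal partitions of any subset of $Y$. There are at most $2^{\Delta+z}$ of them. Put
\[
\rho_e\coloneqq\max\{\text{lowest score in }Y,\ \eta\theta_s/\Gamma^5\},\qquad
\kappa\coloneqq(\Delta+1)r_KB^D,\qquad \sigma_s\coloneqq10\kappa B\theta_{s+3}.
\]
A stall sets aside the items that leaders might buy, as follows.

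\begin{definition}[Claims and Territory]
Each $y\in Y$ makes the following claims against $e$.
\begin{itemize}
\item Consider the two best zones of $e$ for $y$ and, for each test partition, the zone containing their best set in it. Bidder $y$ \emph{claims} those of these zones that they value at $B\theta_s$ or more.
\item If $y\in\calD(e)$, they claim their best part in $\Pi_y$. They also claim their second-best part if they value it at $\rho_e$ or more.
\end{itemize}
Take the leftmost clear, unclaimed zone for which no bidder of $\calD(e)$ is harmful. The \emph{territory} of $e$ is this zone with all claimed parts removed.
\end{definition}

Such a zone exists. At most $z(2+2^{\Delta+z})\le r/(8Q^\Delta)$ zones are claimed, and at most $r/(16Q^\Delta)$ have a harmful bidder in $\calD(e)$.

\begin{definition}[Stall Sale]
The stall $e$ is \emph{open} if the lowest score in $Y$ is at most $\theta_s$ and $V_y<\sigma_s$ for all $y\in Y$. Let $p$ be the price in its label. Simulate the sale of Lemma~\ref{lem:posted} on the territory, with all bidders of $I$ in order and with fixed tie-breaking. A holder of an open stall may buy any set of the items that remain at their turn, at $p/2$ per item.
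\end{definition}

\begin{lemma}\label{lem:stalls}
The stall offer of a bidder $j$ is determined by $v_{-j}$. Simulated purchases of distinct holders are disjoint. If the stall of Lemma~\ref{lem:good} is open, its sale has welfare at least $\theta_s/(128tB\lambda r_K)$.
\end{lemma}
\begin{proof}
The stall and its label come from $Y_j$ and the view of $j$. The territory and openness use only these and valuations outside $I$. The remaining items depend, in addition, only on earlier bidders of $I$. All holders of one stall use the same simulation, and different stalls have disjoint territories by Lemma~\ref{lem:clear}. At most $D$ parts are claimed, so Lemmas~\ref{lem:label}(a) and~\ref{lem:posted} give welfare at least $\psi/4$.
\end{proof}

\section{A Truthful Mechanism for Subadditive Valuations}

We now add offers to the leaders and prove Theorem~\ref{thm:main}.

\subsection{The Mechanism}

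A leader who holds a stall of scale $s$ with $\rho\le\theta_s$ is called the \emph{tenant}. There is at most one, by Lemma~\ref{lem:structure}(c). In this section $e$ and $s$ always denote the tenant's stall and its scale. The other leaders are \emph{regular}, and none of them holds an open stall.

The \emph{delegate} $w$ is the first regular leader who is fit for the labels of all held stalls. The \emph{cells} are the sets in the common refinement of the zones of all held stalls and, if there is a tenant, of the partitions $\Pi_k$ for $k\in\calD(e)\cap Z$. There are at most $\kappa$ cells. Define
\[
\tau\coloneqq\eta W/\Gamma^5,\qquad\rho^*\coloneqq\max\{\rho,\tau\},\qquad g\coloneqq BW,\qquad q\coloneqq10\kappa B\Gamma W,\qquad\Lambda\coloneqq8\kappa q .
\]

\begin{lemma}\label{lem:common}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The objects just defined, as well as $\calN(e)$, $\calD(e)$ and $\rho_e$, are determined by the set $Z$ and the valuations of the non-leaders.
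\item Let $e'$ be held by a non-leader or by the tenant, and let $s'$ be its scale. Then $w\in\calD(e')$, the cells form a test partition of $e'$, $B\theta_{s'}\le g$, and $\sigma_{s'}\le q$.
\item If there is a tenant, then $W\le5\theta_{s+3}$, $\ \rho\le\rho_e\le\rho^*\le\theta_s$, and $\kappa g\le\sigma_s$. The stall $e$ is open exactly when all regular leaders have $V_k<\sigma_s$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) All views and all sets $Y_j$ are determined by these data. For the tenant, the lowest-scoring bidder of $Y$ is the non-leader $u$. Now apply Lemma~\ref{lem:neighbors}(b).

(b) The set $Y$ of $e'$ consists of the regular leaders and at most one other bidder. The labels of the other held stalls form a sublist of $\calN(e')$. This gives the first two statements. The inequalities follow from $\theta_{s'+2}\le W$.

(c) We have $V_u\le B\rho\le B\theta_s$, so $W\le4\theta_{s+3}+V_u\le5\theta_{s+3}$. The rest follows from the definitions.
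\end{proof}

A bidder can \emph{afford} an offer if their value is at least its price. The profile is \emph{crowded} if all regular leaders have score at least $\tau$. It is \emph{crowded without $k$} if this holds for all regular leaders other than $k$.

The following terms apply when there is a tenant.
\begin{itemize}
\item The \emph{goods} of a regular leader $k$ are the zones of $e$, priced at $B\theta_s$, and, if $k\in\calD(e)$, the parts of $\Pi_k$, priced at $\rho_e$. A good of $k$ is \emph{affordable} if $k$ can afford it. Every good is a union of cells.
\item Let $C$ be the tenant's best cell, let $\nu$ be their value for it, and let $J$ be the zone of $e$ containing $C$. There is an \emph{alarm} if $\nu\ge q$. A \emph{side good} is a good disjoint from $C$.
\item For a regular leader $k$, replace the claims of $k$ against $e$ by the zone $J$ and, if $k\in\calD(e)$, the part of $\Pi_k$ containing $C$. Let $U^1_k$ be the utility the tenant would then get from the stall sale, were it open. Define $U^0_k$ in the same way, except that $k$ claims no zone. Given $Z$, neither number depends on $v_k$.
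\end{itemize}

\begin{definition}[The Mechanism]\label{def:mechanism}
Every holder of an open stall receives their stall offer. The leaders also receive the following \emph{leader offers}.
\begin{enumerate}
\item[(G)] Each leader is offered $M$, priced at the maximum of $\Lambda$ and the other leaders' values for $M$. If several can afford it, only the first may take it.
\end{enumerate}
A leader receives the remaining offers only if all other leaders value $M$ below $\Lambda$.
\begin{enumerate}
\item[(T)] If $e$ is open, the tenant is offered any one cell, at the first price that applies:
\[
\begin{array}{ll}
g&\text{if the profile is not crowded and no regular leader values a cell at $g$ or more;}\\
4q&\text{if no cell is contained in all affordable goods;}\\
2q&\text{if some zone is affordable;}\\
q&\text{otherwise.}
\end{array}
\]
\end{enumerate}
If there is no alarm (in particular, if there is no tenant):
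\begin{enumerate}
\item[(N1)] A regular leader is offered any one cell at price $g$, if no earlier regular leader values a cell at $g$ or more.
\item[(N2)] The delegate is offered any one part of $\Pi_w$ at price $\rho^*$, if the profile is crowded without $w$ and no other regular leader values a cell at $g$ or more.
\end{enumerate}
If there is an alarm, a regular leader $k$ receives the offers below. Offers (A2)--(A4) also require that all other regular leaders value $M$ below $\sigma_s$.
\begin{enumerate}
\item[(A1)] $M$ at price $\sigma_s$, if no earlier regular leader can afford this.
\item[(A2)] Any one of $k$'s side goods at its price, if no earlier regular leader can afford a side good.
\item[(A3)] The zone $J$ at price $B\theta_s$ if the profile is crowded without $k$, and otherwise any one cell inside $J$ at price $g$. This offer is made if no other regular leader can afford a side good, no earlier regular leader could afford this same offer, and $\nu<\min\{4q,\,2q+U_k^1\}$.
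\item[(A4)] If $k=w$, the part of $\Pi_w$ containing $C$ at price $\rho^*$. This offer is made if the profile is crowded without $w$, no other regular leader can afford a side good or a zone, and $\nu<\min\{2q,\,q+U^0_w\}$.
\end{enumerate}
Each bidder takes a single utility-maximizing option, possibly nothing. Ties favor leader offers, and favor (A2) over (A3) and (A4). Remaining ties follow the fixed orders used above, so a bidder who uses a stall takes their simulated purchase.
\end{definition}

\subsection{Truthfulness}

\begin{lemma}
The mechanism is truthful and individually rational, and its payments are nonnegative.
\end{lemma}
\begin{proof}
Fix $j$ and $v_{-j}$. If $j$ is a leader, then $Z$ consists of $j$ and the $z-1$ highest-scoring other bidders. By Lemma~\ref{lem:common}(a), the leader offers to $j$ are then determined by $v_{-j}$. Let the menu of $j$ consist of these offers, their stall offer, and the empty bundle at price zero. It is independent of $v_j$.

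As a leader, $j$ chooses from the whole menu, except that they may lose a tie in (G) at utility zero. Suppose $j$ is not a leader, and let $\rho$ be the $z$-th highest score among the others, which is the value used in the menu. Then the score of $j$ is at most $\rho$, and $V_j\le B\rho$. Each leader offer is either a part of $\Pi_j$ at a price of at least $\rho$, or has a price of at least $B\rho$. None gives positive utility. So $j$ always receives a utility-maximizing entry of the menu.
\end{proof}

\subsection{Feasibility}

The key observation is that a leader with no affordable side good has a known effect on the tenant.

\begin{lemma}\label{lem:exact}
Suppose there is a tenant, and the regular leader $k$ can afford no side good. Let $U$ be the tenant's utility from the stall sale, were it open.
\begin{enumerate}[label=(\alph*)]
\item If $k$ can afford $J$, then $U=U^1_k$.
\item If $k\in\calD(e)$ can afford a part but cannot afford $J$, then $U=U^0_k$.
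\end{enumerate}
\end{lemma}
\begin{proof}
Every zone other than $J$ is worth less than $B\theta_s$ to $k$. So the only zone that $k$ claims is $J$ in case (a), and they claim none in case (b). If $k\in\calD(e)$, some part is worth at least $\rho_e$ to them; in case (a) this is because their score is at least $\theta_s$. Only the part containing $C$ can be worth that much, so it is the only part they claim.
\end{proof}

\begin{lemma}
The bundles chosen by the bidders are pairwise disjoint.
\end{lemma}
\begin{proof}
Stall purchases are disjoint from each other by Lemma~\ref{lem:stalls}. A bidder who takes (G) values $M$ at $\Lambda$ or more. This closes the stalls of all other bidders and cancels their other offers. So assume that nobody takes (G).

\smallskip
\textbf{Case 1: No alarm.}
At most one leader offer is taken. Indeed, at most one bidder can take (N1), and then no other bidder is offered (N2). Since $\nu<q$, the tenant can afford (T) only at price $g$. In that case nobody can afford (N1). Nobody takes (N2) either, since the profile would then be crowded.

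Let $e'$ be an open stall of scale $s'$, held by someone other than the buyer. The buyer belongs to its set $Y$. A purchased cell is the buyer's best set in a test partition of $e'$, and it is worth at least $g\ge B\theta_{s'}$. So its zone is claimed. A purchased part is the best part of $w\in\calD(e')$, so it is claimed. In both cases the purchase avoids the territory of $e'$.

\smallskip
\textbf{Case 2: Alarm.}
The tenant values $M$ at $q$ or more, so all stalls of non-leaders are closed. A bidder who takes (A1) closes $e$ and leaves no other bidder an offer they can afford. So assume that nobody takes (A1).

At most one regular leader buys. If $k$ takes (A2), nobody else takes (A2)--(A4). If $k$ takes (A3), they can afford $J$, so nobody else is offered (A4). Two bidders taking (A3) would both have score at least $\theta_s\ge\tau$. They would face the same version of the offer, and the later one would not receive it.

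The purchase of a regular leader $k$ avoids the territory of $e$. A zone or part bought in (A2) is affordable and is among the two best for $k$, so it is claimed. A bidder who takes (A3) or (A4) was also offered (A2), at no higher price, and ties favor (A2). So in (A3) the zone $J$ is their best zone, and in (A4) the part is their best part. Both are claimed.

It remains to consider (T), in which the tenant would buy $C$. Side goods avoid $C$. We show that the tenant declines (T) whenever (A3) or (A4) is taken. In either event the profile is crowded or some regular leader values a cell at $g$ or more, so the price in (T) is not $g$.

Suppose $k$ takes (A3).
\begin{itemize}
\item If $k$ can afford no side good, then every affordable good contains $C$, and $J$ is affordable. The price is $2q$. By Lemma~\ref{lem:exact}(a), $\nu-2q<U_k^1=U$, so the tenant prefers the stall.
\item If $k$ can afford a side good, we claim that the price is $4q>\nu$. Otherwise one cell lies in all affordable goods. Since $J$ is affordable, no other zone is. So the side good is a part $P$, and it is the only part that $k$ can afford. Subadditivity gives
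\[
V_k-B\theta_s<v_k(P)+(B-1)\rho_e-B\theta_s\le v_k(P)-\rho_e .
\]
Then $k$ prefers $P$ to (A3), a contradiction.
\end{itemize}

Suppose $w$ takes (A4), so the part containing $C$ is affordable. If $w$ can afford another part or a zone, the price is at least $2q>\nu$. Otherwise the price is $q$, and Lemma~\ref{lem:exact}(b) gives $\nu-q<U^0_w=U$.
\end{proof}

\subsection{Approximation Guarantee}

Let $\ALG$ be the welfare of the mechanism, let $V_{\max}\coloneqq\max_iV_i$, and let $\omega\coloneqq\eta W/(5\Gamma^8)$. By Lemma~\ref{lem:common}(c), every leader offer has price at least $\omega$. So $\ALG\ge\omega$ if any leader offer is taken. The same holds if the tenant can obtain utility at least $g$.

\begin{lemma}\label{lem:welfare}
$\ALG\ge\max\{\omega,\ V_{\max}-\Lambda\}$.
\end{lemma}
\begin{proof}
\textbf{Case 1: Some leader values $M$ at $\Lambda$ or more.}
This includes the case $W=0$. Non-leaders have $V_i\le W\le\Lambda$, so the leader $k$ who may take (G) has $V_k=V_{\max}$. If another leader also values $M$ at $\Lambda$ or more, then $k$ has no other offer and takes $M$. Otherwise (G) costs $\Lambda$, so the utility of $k$ is at least $V_{\max}-\Lambda$. Moreover, either $k$ takes a leader offer, or $k$ is the tenant and $e$ is open. In the latter case (T) gives utility at least $\Lambda/\kappa-4q\ge g$.

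In the remaining cases $W>0$ and $V_{\max}<\Lambda$, so it suffices to show $\ALG\ge\omega$.

\smallskip
\textbf{Case 2: No alarm.}
If some regular leader values a cell at $g$ or more, the first such leader buys. Otherwise, if the profile is crowded, the delegate has score at least $\rho^*$ and buys.

Suppose neither holds. All regular leaders then have $V_k<\kappa g$. So a tenant, if there is one, is offered (T) at price $g$, and we are done if $\nu\ge2g$. Otherwise every leader has $V_k<2\kappa g$. Choose $s'$ with $2\theta_{s'+2}\le W<2\theta_{s'+3}$. Some leader has score below $\tau$, so every non-leader has $V_i\le B\tau\le\eta\theta_{s'}$. Hence Lemma~\ref{lem:good} applies. Its stall is open, since $\tau\le\theta_{s'}$ and $2\kappa g<\sigma_{s'}$. Its bidders are non-leaders and have no other offers. By Lemma~\ref{lem:stalls},
\[
\ALG\ge\frac{\theta_{s'}}{128tB\lambda r_K}\ge\omega .
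\]

\textbf{Case 3: Alarm.}
If some regular leader values $M$ at $\sigma_s$ or more, the first such leader buys. Otherwise, if some regular leader can afford a side good, the first such leader buys. Suppose neither holds. Then $e$ is open and every affordable good contains $C$, so the price in (T) is $g$, $2q$ or $q$.
\begin{itemize}
\item \emph{The price is $g$.} The tenant can obtain utility $\nu-g\ge g$.

\item \emph{The price is $2q$.} If the profile is crowded, let $k$ be the first regular leader who can afford $J$. If not, some regular leader values a cell at $g$ or more; let $k$ be the first. That cell lies in $J$, because no other zone is affordable. The score of $k$ is at least $\tau$, so the profile is not crowded without $k$.

In both situations $k$ can afford their version of (A3), and they buy if it is offered. If it is not offered, Lemma~\ref{lem:exact}(a) shows that $\nu\ge4q$ or $\nu-2q\ge U$. So the tenant has utility at least $2q$, or takes (T).

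\item \emph{The price is $q$.} No zone is affordable, so no regular leader values a cell at $g$ or more. Since the price is not $g$, the profile is crowded. The best part of $w$ is worth at least $\rho^*\ge\rho_e$ to them, so it contains $C$. Thus $w$ buys if (A4) is offered. If it is not offered, Lemma~\ref{lem:exact}(b) shows that $\nu\ge2q$ or $\nu-q\ge U$. So the tenant has utility at least $q$, or takes (T).\qedhere
\end{itemize}
\end{proof}

\medskip
\textbf{Communication.}
The mechanism accesses valuations through value queries, demand queries in the stall sales, and evaluations of $\LP$ and $\Phi_p$. The last two are linear programs with at most $m+n$ constraints besides nonnegativity. Their values can be found exactly by running the ellipsoid method on the dual~\cite{GLS88}, as in~\cite{NS06}. To separate, each bidder reports a violated dual constraint of their own if there is one. Each evaluation takes polynomially many bits.

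There are $n$ views and $O(n)$ dyadic intervals. Each view requires $O_t(1)$ scales, gaps, guesses, shifts and test partitions. A run of Definition~\ref{def:label} makes $O_t((nB)^D)$ evaluations. Every partition has at most $m$ nonempty sets, and the numbers $U_k^0,U_k^1$ require $2z$ further simulations. All prices and thresholds have $O_t(b+\lambda)$ bits. Since $D$ is an absolute constant, the total is $O_t((mnb)^{C_0})$ bits for an absolute constant $C_0$.

\medskip
\textbf{Wrapping Up.}
By Lemma~\ref{lem:welfare},
\[
\OPT\le W+zV_{\max}\le W+z\Lambda+z\ALG\le\Big(\frac{5\Gamma^8}{\eta}\big(1+80z\kappa^2B\Gamma\big)+z\Big)\ALG .
\]
The ratio is $O_t(B^{2D+16}\lambda^{15})$, where $B=m^{1/t}$. Taking $t>(2D+16)/\varepsilon$ proves Theorem~\ref{thm:main}. For Corollary~\ref{cor:main}, let $t$ grow with $m$ so slowly that all factors depending only on $t$ are $O(\log m)$. \qed

\section{Conclusion}

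For subadditive bidders, a deterministic truthful mechanism with polynomial communication can be $m^{o(1)}$-approximate. The $\sqrt m$ barrier for MIR mechanisms therefore does not extend to deterministic truthful mechanisms in general. Two questions remain.

\medskip
\textbf{The Exact Guarantee.}
Our constants grow very quickly with $t$, so the $o(1)$ term in the exponent decays very slowly. We do not know whether a polylogarithmic approximation is possible, or whether the dependence on $\log n$ can be removed.

\medskip
\textbf{Demand Queries.}
Evaluating $\Phi_p$ asks a bidder to optimize over their $p$-supported sets, which is not a demand query. Value queries alone cannot give our guarantee~\cite{DV16}. We leave open whether value and demand queries together suffice.

\appendix

\section{Missing Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:district}]
The case $c=1$ is trivial, since $x^{d,1}=x$. Each $x$ has at least $z$ free districts. Spread weight $1$ evenly over the pairs $(x,d)$ with $d$ free for $x$.

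For $c\in\{0,2\}$ and a multiset $y$, call the set of pairs with $x^{d,c}=y$ a \emph{class}. Each pair lies in two classes. Within a class, $d$ determines $x$: the elements of $y$ smaller than every slot of $d$ were unchanged, and the others were moved by $c-1$. So a class has at most $2z$ pairs, and its weight is at most $2$.

We now round the weights. Suppose $F>0$ of them lie strictly between $0$ and $1$. Freeze the others. Preserve the total weight of each $x$, and of each class that has at least five fractional weights. An $x$ with a fractional weight has at least two, so these requirements are at most $F/2+2F/5<F$ linear equations. We can therefore move the fractional weights, preserving the equations, until one reaches $0$ or $1$. Repeat until all weights are integral.

Each $x$ now has exactly one district of weight $1$, which we call $\dist(x)$. The weight of a class was preserved until it had at most four fractional weights, so its final weight is at most $6$.
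\end{proof}

\end{document}
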